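# Finite étale covers of p-adic varieties, relative p-adic monodromy, and the p-adic section conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a $p$-adic affinoid, or a projective $p$-adic curve of genus at least two. We prove that the absolute Galois group of every Berkovich point of $X$ injects into $\pi_1(X)$. Together with the known local monodromy theorems, this proves the Liu–Zhu conjecture for smooth affinoids and smooth projective curves: de Rham local systems become semistable on a finite étale cover. For smooth quasi-projective varieties we prove the analogue with de Jong coverings. Together with theorems of Pop–Stix and Koenigsmann, the injectivity also proves the $p$-adic section conjecture.

## 1. Introduction

Throughout, $p$ is any prime, $K/\mathbb Q_p$ is finite, $C=\mathbb C_p$, and $|p|=1/p$. Finite étale covers are surjective, and $\pi_1$ is the profinite group classifying them. For a Berkovich point $x$, we write $\mathcal H(x)$ for its completed residue field and $G_x$ for the absolute Galois group of $\mathcal H(x)$. A local system is *pointwise semistable* if its fibre at every classical point is semistable.

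### Previous results

De Rham representations of $G_K$ are potentially semistable, by Berger [Bg] and André, Kedlaya and Mebkhout. Liu and Zhu [LZ, Remark 1.4] conjectured the relative version: a de Rham local system becomes pointwise semistable on a **finite étale** cover. Extending the ground field does not suffice [LL].

Shimizu [Sh] proved the statement near a classical point. Mondal [Mo] considered the special case of finite $E$-height local systems on small affinoids (see Remark 4.3). The strongest results are the following.

- Diao, Moon and Yao [DMY] proved that a de Rham local system on a projective curve becomes semistable on a finite, possibly **ramified**, cover.
- The sequel [II] to Du's work on Newton polygons proves the local theorem below in every dimension. For projective curves it is in [DMY, §1.5].

> **(LM)** [II, Theorem 1.4]. A de Rham local system on a smooth rigid space $X/K$ becomes pointwise semistable on the members of some étale covering $\{U_i\to X\}$.

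Both papers leave the finite étale conjecture open. The paper [II] also records the conjecture that a de Rham $\mathbb Q_p$-local system becomes pointwise semistable on a *de Jong covering*. This is a surjective map which, over a neighbourhood of each Berkovich point, is a disjoint union of finite étale covers [dJ].

### New results

**Theorem A.** *Let $X$ be either*

1. *a connected affinoid over a complete extension of $\mathbb Q_p$, or*
2. *a smooth projective geometrically connected curve of genus $\ge2$ over $K$ or $C$.*

*Then $G_x\to\pi_1(X)$ is injective for every Berkovich point $x$ of $X$.*

Equivalently, for every finite extension $L/\mathcal H(x)$ there is a finite étale cover $Y\to X$ such that $L$ embeds in $\mathcal H(y)$ for all $y$ above $x$.

In particular, every type 2 point of such a curve acquires positive genus in some finite étale cover. That consequence is *resolution of nonsingularities*, proved over $\overline{\mathbb Q}_p$ by Mochizuki and Tsujimura [MT] after work of Tamagawa [Ta] and Lepage [Le]. We do not use their theorem.

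**Theorem B** (Liu–Zhu conjecture for affinoids and curves). *Let $X/K$ be a smooth affinoid of any dimension, or a smooth projective curve. Every de Rham $\mathbb Z_p$-local system on $X$ becomes pointwise semistable on a finite étale cover $Y\to X$.*

For projective curves we may enlarge $K$ so that $Y$ has a semistable model. The pullback is then a semistable local system in Faltings's sense, by [GY, Theorem 1.1].

**Theorem C.** *Let $X/K$ be a smooth rigid space with a quasi-compact immersion into the analytification of a quasi-projective variety. Every de Rham $\mathbb Q_p$-local system on $X$ becomes pointwise semistable on a de Jong covering.*

This includes all smooth quasi-projective varieties and all smooth closed analytic subspaces of affine space.

**Theorem D** ($p$-adic section conjecture). *Let $X/K$ be a smooth projective geometrically connected curve of genus $\ge2$. The natural map from $X(K)$ to the set of $\pi_1(X_{\bar K})$-conjugacy classes of continuous sections of $\pi_1(X)\to G_K$ is bijective.*

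The birational version of Theorem D is due to Koenigsmann [Ko], and the valuative version to Pop and Stix [PS]. Theorem A connects the two. We know of no published proof of Theorem D, although we cannot exclude a recent independent announcement.

**Scope.** Theorems A and D rely only on published results. Theorems B and C also use (LM), from the preprints cited above. We do not prove the finite étale conjecture for proper varieties of dimension $\ge2$ or for non-quasi-compact spaces.

**Method.** Krasner's lemma realises any extension of $\mathcal H(x)$ in a ramified cover, so the problem is to remove the ramification. On an affinoid we perturb the equation. This is a mixed characteristic form of Abhyankar's trick (compare [Ac]).

On a projective curve we make all ramification indices prime to $p$ and then cut out the branch points, by patching in the style of Harbater and Raynaud. To find places where we can cut, we use Lepage's idea [Le] of studying $\mu_{p^n}$-torsors near the zeros of their differential forms.

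## 2. Affinoids

Let $S$ be an affinoid with algebra $A$. Norms of functions are supremum norms.

**Lemma 2.1.** *Let $P\in A[y]$ be monic of degree $d\ge1$. There are a finite étale cover $S'\to S$ and a function $y\in\mathcal O(S')$ with $\|P(y)\|\le1$. If $S$ is reduced, then $S'$ has a section over every affinoid subdomain $W$ with $\|P(0)\|_W\le|p|$.*

*Proof.* Let $c\ge1$ bound the norms of the coefficients of $P$. Choose $\lambda\in\mathbb Q_p^\times$ with $|\lambda|c<1$, and then $n\ge1$ with $|p|^nc^d<|\lambda|$. Put
$$Q(y)=(1+P(y))^{p^n}-1-\lambda y,\qquad \mathcal O(S')=A[y]/(Q).$$
Since $Q$ is monic, $S'\to S$ is finite, flat and surjective.

Consider a point of $S'$. If $|y|>c$ there, then $|1+P(y)|^{p^n}=|y|^{dp^n}>|1+\lambda y|$, which is impossible. So $|y|\le c$. It follows that $|1+P(y)|=1$ and $|P(y)|\le1$. Also $|P'(y)|\le c^d$, so
$$|Q'(y)|=\bigl|p^n(1+P(y))^{p^n-1}P'(y)-\lambda\bigr|=|\lambda|\ne0.$$
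Thus $S'\to S$ is étale.

A section over $W$ is a fixed point in $\mathcal O(W)$ of
$$\Phi(y)=\lambda^{-1}\bigl((1+P(y))^{p^n}-1\bigr).$$
On the ball $\|y\|\le|p|/c$, the map $P$ is $c$-Lipschitz and $\|P(y)\|\le|p|$. For $\|\alpha\|,\|\beta\|\le|p|$, the binomial theorem gives
$$\|(1+\alpha)^{p^n}-(1+\beta)^{p^n}\|\le|p|^n\|\alpha-\beta\|.$$
Hence $\Phi$ preserves the ball and has Lipschitz constant at most $|p|^nc/|\lambda|<1$. It therefore has a fixed point. ∎

**Proposition 2.2.** *Let $s$ be a Berkovich point of $S$ and let $L/\mathcal H(s)$ be finite. There is a finite étale cover $S'\to S$ such that $L$ embeds over $\mathcal H(s)$ in $\mathcal H(s')$ for every $s'$ above $s$.*

*Suppose also that $S$ is reduced, that $W$ is an affinoid subdomain, and that some $g\in A$ satisfies $\|g\|_W<1<|g(s)|$. Then $S'$ can be chosen to have a section over $W$.*

*Proof.* The fraction field of the image of $A$ is dense in $\mathcal H(s)$. By Krasner's lemma and a rescaling of the variable, $L$ is defined by a monic $P_0\in A[y]$, of degree $d$ say, which is irreducible over $\mathcal H(s)$. Krasner's lemma also gives $\epsilon>0$ such that $\mathcal H(s)(\theta)$ contains a root of $P_0$ whenever $\theta$ is algebraic and $|P_0(\theta)|\le\epsilon$.

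For the first assertion take $g=1/p$. In both cases apply Lemma 2.1 to the monic polynomial
$$P(y)=g^{Nd}P_0(y/g^N)\in A[y],$$
with $N$ large. At every $s'$ above $s$ we get $|P_0(y/g^N)|\le|g(s)|^{-Nd}\le\epsilon$. In the second case, $P(0)=g^{Nd}P_0(0)$ has norm at most $|p|$ on $W$. ∎

This proves Theorem A(1).

## 3. Projective curves

In this section curves are smooth and projective over $C$, and are viewed as Berkovich spaces. Fix an odd prime $\ell\ne p$.

A *cover* of a connected curve $X$ is a finite surjective map from a possibly disconnected curve. For $T\subset X(C)$, a *$T$-cover* is a cover unramified outside $T$. These are stable under normalised fibre products and Galois closures.

For $x\notin X(C)$, the geometric fibre $V_x$ of a cover $V$ is a finite $G_x$-set. Put
$$N_x(T)=\{\gamma\in G_x:\ \gamma\text{ acts trivially on }V_x\text{ for every }T\text{-cover }V\}.$$
We must show that $N_x(\emptyset)=1$ when $X$ has genus at least 2.

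A *coordinate* at $b\in X(C)$ is an isomorphism $z$ from an open neighbourhood of $b$ onto an open disc of radius $>1$, with $z(b)=0$. For $\rho\in(0,1)\setminus p^{\mathbb Q}$, let $\eta_\rho$ be the type 3 point bounding the disc $\{|z|<\rho\}$.

We use the following standard facts ([B1, Chapters 3–4], [B2, §3.4], [BPR]).

- **(F1)** Covers can be glued over open coverings, and the result is algebraic by GAGA. A finite étale cover which splits over $\mathcal H(x)$ splits near $x$. A type 3 point has a basis of neighbourhoods which are open annuli.
- **(F2)** Over a sufficiently small disc around $b$, a cover has the *standard form* $\coprod_j\{w^{e_j}=z\}$.
- **(F3)** Let $X$ have genus $\ge2$. The points with no open disc neighbourhood form a finite connected graph, the skeleton $\Sigma(X)$. Its vertices have type 2, its leaves have positive genus, and its complement is a disjoint union of open discs.
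- **(F4)** A finite map $X'\to X$ of connected curves of genus $\ge2$ sends $X'\setminus\Sigma(X')$ into $X\setminus\Sigma(X)$ [B1, §4.5].

### 3.1. Changing and removing branch points

**Lemma 3.1.** *Let $F\subset C$ be a subfield, let $V$ be a $\mathbb P^1(F)$-cover of $\mathbb P^1$, and let $y\notin\mathbb P^1(C)$. There is a $\mathbb P^1(F)$-cover $V'$, with all ramification indices in $\{1,\ell\}$, such that $V_y$ embeds in $V'_y$ as a $G_y$-set.*

*Proof.* Replace $V$ by $2\ell$ disjoint copies of itself, and let $n$ be its degree. The ramification indices at any branch point $b$ now form the cycle type of an even permutation $\sigma\in A_n$. The $\ell$-cycles generate the simple group $A_n$, so $\sigma^{-1}$ is a product of, say, $m$ of them.

By the Riemann existence theorem there is a degree $n$ cover $E\to\mathbb P^1_\tau$ with monodromy $\sigma$ at $\infty$, an $\ell$-cycle at each of $1,\dots,m$, and no other branching. It is defined over $\overline{\mathbb Q}\subset C$. By (F2), for some $R\ge1$ it has the form $\coprod\{w^{e_j}=\tau\}$ over $R<|\tau|<\infty$.

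Let $t$ be the standard coordinate on the base of $V$. Put $z=t-b$, or $z=1/t$ if $b=\infty$. Choose a disc $\{|z|<r\}$, not containing $y$, over which $V$ has standard form. Set $z=p^N\tau$, where $|p|^NR<r$. Then $E$ and $V$ are isomorphic over the annulus $|p|^NR<|z|<r$.

Glue $E$ over $\{|z|<r\}$ to $V$ over the complement of $\{|z|\le|p|^NR\}$. This replaces $b$ by the $F$-rational branch points $z=p^Ni$, for $1\le i\le m$, whose indices lie in $\{1,\ell\}$. The fibre at $y$ is unchanged. Do this at every branch point, using disjoint discs. ∎

Call $b\in X(C)$ **$T$-removable** if it has a coordinate $z$ with the following property. For arbitrarily small $\rho\notin p^{\mathbb Q}$, some $T$-cover has a point $a'$ above $\eta_\rho$ such that $\ell$ divides $[\mathcal H(a'):\mathcal H(\eta_\rho)]$.

**Lemma 3.2.** *Let $V\to X$ be a cover with all ramification indices in $\{1,\ell\}$. Suppose that every branch point outside $T$ is $T$-removable. Then $N_x(T)$ acts trivially on $V_x$ for every $x\notin X(C)$.*

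*Proof.* Around the branch points $b\notin T$, choose disjoint discs which avoid $x$ and over which $V$ has standard form. In each disc choose a point $a_b=\eta_\rho$ as in the definition of removability. There is a connected Galois $T$-cover $\pi:X'\to X$ whose local degrees above all the $a_b$ are divisible by $\ell$.

The field $\mathcal H(a_b)$ has algebraically closed residue field and value group $p^{\mathbb Q}\rho^{\mathbb Z}$. Its tame extensions are therefore obtained by extracting roots of $z$, and any Galois extension of degree divisible by $\ell$ contains $z^{1/\ell}$. By (F1), and because $\pi$ is closed, $z$ has an $\ell$-th root on $\pi^{-1}(A_b)$ for some thin annulus $A_b=\{\rho_1<|z|<\rho_2\}$ around $a_b$.

Let $V'$ be the normalisation of $V\times_XX'$. It is a trivial cover of $X'$ over each $\pi^{-1}(A_b)$. Keep $V'$ outside the sets $\pi^{-1}\{|z|\le\rho_1\}$, and glue in the trivial cover of the same degree over each $\pi^{-1}\{|z|<\rho_2\}$.

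We obtain a cover $V''\to X'$ whose composite with $\pi$ is a $T$-cover of $X$. Its fibre at $x$ is $V_x\times X'_x$. So $N_x(T)$ acts trivially on $V_x$. ∎

### 3.2. Finding removable points

The next lemma is a familiar property of nodes of stable curves.

**Lemma 3.3.** *Let $X$ be connected of genus $\ge2$, and let $a\in\Sigma(X)$ have type 3. Some finite étale cover of $X$ has local degree divisible by $\ell$ at a point above $a$.*

*Proof.* First suppose that $X\setminus\{a\}$ is connected. Take an annulus around $a$. Glue the trivial $\mathbb Z/\ell$-torsors on this annulus and on $X\setminus\{a\}$, using $0$ on one side of $a$ and $1$ on the other. This gives a nonzero class $\alpha\in H^1(X,\mathbb Z/\ell)$ which vanishes on $X\setminus\{a\}$.

Algebraic and analytic étale cohomology agree [B2, §7.5], so Poincaré duality gives a class $\beta$ with $\alpha\cup\beta\ne0$. If $\beta$ vanished over $\mathcal H(a)$, it would vanish near $a$. The two classes would then vanish on two open sets covering $X$, forcing $\alpha\cup\beta=0$. So the torsor $\beta$ has local degree $\ell$ at $a$.

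Now suppose that $X\setminus\{a\}$ has two components $X_+$ and $X_-$. By (F3), each contains a loop or a point of positive genus. In either case there is a class $\beta_\pm\in H^1(X,\mathbb Z/\ell)$ which is nontrivial on $X_\pm$. For a loop, use the gluing construction above. For a point of positive genus, lift an étale torsor on the stable reduction which is nontrivial on the normalisation of the corresponding component.

One of $\beta_+$, $\beta_-$ and $\beta_++\beta_-$ is nontrivial on both sides. Let $X'\to X$ be that torsor. If it is nontrivial at $a$, we are done. Otherwise the preimages of $X_+$ and $X_-$ are connected and are joined at $\ell$ points above $a$. None of these points disconnects $X'$, so the first case applies to $X'$. ∎

The next lemma is a variant of Lepage's criterion [Le]. It needs no condition on the order of the zero.

**Lemma 3.4.** *Let $X$ be connected of genus $\ge2$, and let $z$ be a coordinate at $b$. For $n\ge1$, let $X_n\to X$ be $T$-covers given over $\{|z|\le1\}$ by $w^{p^n}=u_n$, where $u_n\in C\langle z\rangle^\times$. Suppose there are a constant $M$ and a nonzero $h\in C\langle z\rangle$ with*
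$$h(0)=0,\qquad \|u_n'/u_n-h\|\le M|p|^n\quad\text{for all }n.$$
*Then $b$ is $T$-removable.*

*Proof.* Fix $\rho\in(0,1)\setminus p^{\mathbb Q}$ and put $D=\{|z|<\rho\}$. By Lemma 3.3, it suffices to find a point above $\eta_\rho$ on the skeleton of a component of some $X_n$. Suppose there is none.

*Step 1: a disc above $D$.* A point of $X_n$ above $\eta_\rho$ has type 3 and lies in an open disc off the skeleton. It therefore bounds a smaller open disc $\Delta=\{|s|<R\}$. By (F4), the larger disc maps into a disc of $X\setminus\Sigma(X)$. So the image of $\Delta$ is the open disc bounded by $\eta_\rho$, which is $D$. Thus $\Delta$ is a connected component of the preimage of $D$.

*Step 2: splitting near $b$.* Write $h_n=u_n'/u_n=\sum_k h_{n,k}z^k$. Since $u_n$ is a unit, $|h_{n,k}|\le1$ for all $k$. Since $h(0)=0$, we have $|h_{n,0}|\le M|p|^n$. Put
$$\lambda_n=\sum_{k\ge1}h_{n,k-1}z^k/k,\qquad r_n=|p|^{2n/3}.$$
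Using $|1/k|\le k$, we find for large $n$ that
$$\|\lambda_n/p^n\|_{|z|\le r_n}\le\max\bigl(Mr_n,\ 2|p|^{n/3}\bigr).$$
The right side tends to $0$. Hence, for large $n$, the series $\exp(\lambda_n/p^n)$ converges on $|z|\le r_n$ and is a $p^n$-th root of $u_n/u_n(0)$. So $X_n$ splits over this disc, and $\Delta\to D$ has a section $\sigma$ over it.

*Step 3: comparing derivatives.* The map $\Delta\to D$ is étale. Thus $dz/ds$ is a unit on an open disc, and has constant absolute value $\delta$. Cauchy's estimate for $s\circ\sigma$ gives $\delta^{-1}\le R/r_n$.

The function $w$ is also a unit on $\Delta$, so $|w^{-1}dw/ds|\le1/R$. Differentiating $w^{p^n}=u_n$ now gives, everywhere on $D$,
$$|h_n|=|p|^n\,\bigl|w^{-1}dw/ds\bigr|\,\delta^{-1}\le|p|^n/r_n=|p|^{n/3}.$$
Letting $n\to\infty$ gives $h=0$ on $D$, a contradiction. ∎

### 3.3. Covers of the line with rational branch points

**Proposition 3.5.** *On $\mathbb P^1$, we have $N_y(\mathbb P^1(\mathbb Q))=1$ for every $y\notin\mathbb P^1(C)$.*

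*Proof.* We first show that every $\beta\in\overline{\mathbb Q}\setminus\mathbb Q$ is $\mathbb P^1(\mathbb Q)$-removable. Let $P\in\mathbb Q[t]$ be its minimal polynomial, of degree $d$. Partial fractions give integers $m\ne0$ and $m_0,\dots,m_d$ with
$$\frac{mP(t)}{\prod_{i=0}^d(t-i)}=\sum_{i=0}^d\frac{m_i}{t-i}.$$
For $u=\prod_i(t-i)^{m_i}$, the form $du/u$ is nonzero and vanishes at $\beta$.

Let $H$ be the genus two curve $v^2=\prod_{i=0}^4(t-i)$, and let $T\subset H(C)$ be the preimage of $\mathbb P^1(\mathbb Q)$. The map $H\to\mathbb P^1$ is a local isomorphism at a point $b$ above $\beta$. Apply Lemma 3.4 at $b$ to the $T$-covers of $H$ defined by $w^{p^n}=u$, taking $u_n=u$ on a small disc. It shows that $b$ is $T$-removable. Every $T$-cover of $H$ is a $\mathbb P^1(\mathbb Q)$-cover of $\mathbb P^1$, so $\beta$ is $\mathbb P^1(\mathbb Q)$-removable.

Now let $L/\mathcal H(y)$ be finite. Since $\overline{\mathbb Q}$ is dense in $C$, the field $\overline{\mathbb Q}(t)$ is dense in $\mathcal H(y)$. By Krasner's lemma, $L$ is the fibre at $y$ of a cover defined over $\overline{\mathbb Q}$.

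Apply Lemma 3.1 to this cover with $F=\overline{\mathbb Q}$, and then Lemma 3.2 with $T=\mathbb P^1(\mathbb Q)$. We find that $N_y(\mathbb P^1(\mathbb Q))$ fixes every embedding of $L$ in $\overline{\mathcal H(y)}$. Since $L$ is arbitrary, this group is trivial. ∎

### 3.4. Proof of Theorem A(2)

For a smooth rigid space $U/C$ there is a functorial $\mathbb Z_p$-linear Hodge–Tate map
$$\mathrm{HT}:H^1(U_{\mathrm{pro\acute et}},\mathbb Z_p(1))\to H^0(U,\Omega^1).$$
We use three standard properties ([S3, §3.3], [S2, §5]).

1. It sends the Kummer class of a unit $u$ to $du/u$.
2. For a projective curve $U$, its image spans $H^0(U,\Omega^1)$ over $C$. This is the Hodge–Tate exact sequence.
3. For the circle $U=\{|z|=1\}$, its image is bounded. Indeed, it factors through $H^1(U,\widehat{\mathcal O}^+(1))$, which is free of rank one over $\mathcal O_C\langle z^{\pm1}\rangle$ up to bounded torsion.

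Let $X/C$ be connected of genus $\ge2$.

*Every zero $b$ of a nonzero form $\omega=\mathrm{HT}(c)$ is $\emptyset$-removable.* Let $X_n\to X$ be the étale $\mu_{p^n}$-torsor defined by $c$, and choose a coordinate $z$ at $b$. The disc $\{|z|\le1\}$ has trivial Picard group, so over it $X_n$ has the form $w^{p^n}=u_n$. On this disc, $c$ differs from the Kummer class of $u_n$ by a multiple of $p^n$. The supremum norm on the disc can be computed on the circle $|z|=1$. So properties 1 and 3 give
$$\|u_n'/u_n-\omega/dz\|\le M|p|^n,$$
with $M$ independent of $n$. Lemma 3.4 applies.

By property 2, the image of HT contains two $C$-linearly independent forms $\omega_1,\omega_2$. They define a finite map
$$f=\omega_1/\omega_2:X\to\mathbb P^1.$$
If $f(b)=[m_1:m_2]$ with $m_1,m_2\in\mathbb Z$, then $b$ is a zero of the nonzero form $m_2\omega_1-m_1\omega_2$, which lies in the image of HT. Hence **every point of $f^{-1}(\mathbb P^1(\mathbb Q))$ is $\emptyset$-removable**.

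Let $x\notin X(C)$ and $y=f(x)$, so that $G_x\subset G_y$. Let $V$ be any $\mathbb P^1(\mathbb Q)$-cover of $\mathbb P^1$, and take $V'$ as in Lemma 3.1 with $F=\mathbb Q$. The normalised pullback $f^*V'$ has ramification indices in $\{1,\ell\}$, and all its branch points are $\emptyset$-removable.

By Lemma 3.2, $N_x(\emptyset)$ acts trivially on $(f^*V')_x=V'_y$, and hence on $V_y$. Proposition 3.5 now gives
$$N_x(\emptyset)\subset N_y(\mathbb P^1(\mathbb Q))=1.$$
For $x\in X(C)$ the group $G_x$ is trivial. This proves the theorem over $C$.

Finally, let $X$ be defined over $K$. An element of $\ker(G_x\to\pi_1(X))$ acts trivially on $\bar K$. It therefore lies in $G_{\bar x}$, where $\bar x$ is the point of $X_C$ whose residue field is the completion of $\mathcal H(x)\bar K$. Since $\pi_1(X_C)=\pi_1(X_{\bar K})$ injects into $\pi_1(X)$, the element is trivial. ∎

## 4. The Liu–Zhu conjecture

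In Sections 4 and 5, rigid spaces are adic spaces. A point has the same completed residue field as its rank one generisation, which is a Berkovich point.

Fix an étale covering $\mathcal U=\{U_i\to X\}$. For a map $Y\to X$, call $y\in Y$ *good* if some open neighbourhood of $y$ admits an $X$-morphism to some $U_i$. The good locus is open, and points above good points are good. We say that $Y$ *splits* $\mathcal U$ if all its points are good. In that case, a local system which is pointwise semistable on every $U_i$ is pointwise semistable on $Y$.

**Lemma 4.1.** *For each $y\in Y$ there is a finite extension $L_y/\mathcal H(y)$ with the following property. Let $Y'\to Y$ be finite étale, and suppose that $L_y$ embeds in $\mathcal H(y')$ for all $y'$ above $y$. Then all points of $Y'$ above some neighbourhood of $y$ are good.*

*Proof.* Choose $u\in U_i\times_XY$ above $y$. By [Hu, Lemma 2.2.8], a neighbourhood $U$ of $u$ is open in a finite étale cover $\bar U$ of a neighbourhood of $y$. Let $L_y$ be a finite Galois extension splitting the fibre of $\bar U$ at $y$.

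For $y'$ as in the statement, $\bar U\times_YY'$ splits over $\mathcal H(y')$, and hence near $y'$ [S1, Lemma 7.5(i)]. One of its sheets sends $y'$ to $u$. That sheet maps a smaller neighbourhood of $y'$ into $U$, so $y'$ is good. Since finite maps are closed, the image of the bad locus of $Y'$ is a closed set avoiding $y$. ∎

**Proposition 4.2.** *For $X$ as in Theorem A, every étale covering of $X$ is split by a finite étale cover.*

*Proof.* Theorem A and Lemma 4.1 give, for each $x\in X$, a finite étale cover which is good above a neighbourhood of $x$. Finitely many of these neighbourhoods cover $X$. Take the fibre product of the corresponding covers. ∎

**Proof of Theorem B.** Let $\mathbb L$ be the local system. We may enlarge $K$ and pass to connected components. For affinoids and for curves of genus $\ge2$, apply Proposition 4.2 to the covering given by (LM). In genus zero, $\pi_1(X)=G_K$ and the classical theorem applies.

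In genus one we may assume that $X$ is an elliptic curve with good or split multiplicative reduction. Pull back by a multiplication map and enlarge $K$. We can then assume that:

- $\mathbb L/p^2$ is constant;
- the fibre $\mathbb L_0$ at the origin is semistable;
- the eigencharacters $\chi$ of the abelian group $\pi_1(X_{\bar K})$ on $\mathbb L_0\otimes\overline{\mathbb Q}_p$ are $G_K$-invariant.

Each $\chi$ is determined by $\log\chi$, which is a $G_K$-invariant linear form on the Tate module $T_pX$. With good reduction this form is zero, by the weights of crystalline Frobenius. For a Tate curve it kills $\mathbb Z_p(1)$. Then $\chi$ comes from the tower $\mathbb G_m/q^{p^n\mathbb Z}\to X$, in which every classical point splits completely.

In both cases $\chi$ extends to a character $\tilde\chi$ of $\pi_1(X)$ which is trivial at every classical point. The irreducible constituents of $\mathbb L\otimes\overline{\mathbb Q}_p$ therefore have the form $\tilde\chi\otimes W$, with $W$ a representation of $G_K$. So at each classical point $x$, the representations $\mathbb L_x[1/p]$ and $\mathbb L_0[1/p]|_{G_{K(x)}}$ have the same semisimplification.

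A de Rham representation with semistable semisimplification is semistable, because $D_{\mathrm{pst}}$ is exact and inertia acts on it through a finite group. ∎

**Remark 4.3.** The finite height local systems of [Mo] are de Rham. Indeed, restricting the Breuil–Kisin module along a Frobenius-equivariant map $\mathfrak S\to W(k')[[u]]$ gives finite height at one classical point. Gao's theorem [Ga] and the rigidity theorem of [LZ] then apply. So Theorem B covers these local systems.

The particular cover proposed in [Mo] extracts no roots of the invertible coordinates, and does not suffice in general. Suppose $\zeta_p\in K$. The permutation local system of $t^{1/p}$ on the circle $|t|=1$ has height zero. Over any finite $K'/K$ with uniformiser $\varpi$, its fibre at $t=1+\varpi$ is ramified with finite image, so it is not semistable.

## 5. De Jong coverings

A $\mathbb Q_p$-local system has a lattice étale locally. Theorem C therefore follows from (LM) and the next statement.

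**Theorem 5.1.** *Let $X\to Q^{\mathrm{an}}$ be a quasi-compact immersion, where $Q/K$ is quasi-projective. Every étale covering $\mathcal U$ of $X$ is split by a de Jong covering.*

*Proof.* **Step 1: the open polydisc.** Suppose instead that $X$ has a quasi-compact immersion into an open unit polydisc $\mathbb D$, with coordinates $z_i$. Let $\mathbb B$ be the closed unit polydisc. Put $B_j=\{|z_i|\le|p|^{1/j}\text{ for all }i\}$ for $j\ge1$, and $B_j=\emptyset$ for $j\le0$.

We construct finite étale covers $\cdots\to S_1\to S_0=\mathbb B$ such that:

- (a) $S_j\times_{\mathbb B}(X\cap B_j)$ splits $\mathcal U$;
- (b) $S_{j+1}\to S_j$ has a section over $W_j=S_j|_{B_{j-1}}$.

Given $S_j$, consider the quasi-compact space $Z=S_j\times_{\mathbb B}(X\cap B_{j+1})$. Let $y\in Z$ be a bad point, and let $s$ be the rank one generisation of its image in $S_j$. Then $\mathcal H(s)=\mathcal H(y)$.

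By (a), $y$ does not lie above $B_j$. If $j\ge2$, then $|z_i(s)|\ge|p|^{1/j}$ for some $i$, and $g=z_i^{2j-1}/p^2$ satisfies $\|g\|_{W_j}<1<|g(s)|$. If $j\le1$, then $W_j$ is empty.

Proposition 2.2 and Lemma 4.1 therefore give a finite étale cover of $S_j$ which has a section over $W_j$ and is good above a neighbourhood of $y$ in $Z$. The bad locus of $Z$ is closed, so finitely many such neighbourhoods cover it. Let $S_{j+1}$ be the fibre product over $S_j$ of the corresponding covers.

The sections in (b) are open and closed immersions $W_j\to W_{j+1}|_{B_{j-1}}$. Put $E=\bigcup_jW_j$. Then $E\to\mathbb D$ is surjective, and over each $B_j$ it is a disjoint union of finite étale covers. By (a), $E\times_{\mathbb D}X$ splits $\mathcal U$.

**Step 2: reduction to the polydisc.** Choose an ample line bundle $\mathcal L$ on $Q$ and sections $s_0,\dots,s_n$ whose nonvanishing loci are affine and cover $Q$. For suitable $k$, there are finitely many sections of $\mathcal L^k$ whose quotients by $s_i^k$ generate the coordinate rings of these loci. They embed $Q$ as a closed subscheme of the total space $V$ of $\mathcal O(k)^{\oplus m}$ over $\mathbb P^n$.

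We use two de Jong coverings.

- The Gross–Hopkins period map $\mathbb D^n\to\mathbb P^n$ is defined over $\mathbb Q_p$ by $n+1$ functions without common zero [GH, §23]. It is a de Jong covering [dJ, Proposition 7.2]. This property can be checked over $C$: it says that, locally on the base, the components of the preimage are compact.
- The map $z\mapsto\log(1+z)$ from $\mathbb D^1$ to $\mathbb A^1$ is a disjoint union of finite étale covers over every closed disc. Indeed, for large $N$, its equation over that disc is $(1+z)^{p^N}=\zeta\exp(p^Nt)$ with $\zeta\in\mu_{p^\infty}$.

The first map trivialises $\mathcal O(1)$. We thus obtain
$$\mathbb D^{n+m}\longrightarrow\mathbb D^n\times\mathbb A^m\cong\mathbb D^n\times_{\mathbb P^n}V^{\mathrm{an}}\longrightarrow V^{\mathrm{an}}.$$
Every Berkovich point of $V^{\mathrm{an}}$ has an affinoid neighbourhood whose preimage in $\mathbb D^{n+m}$ is a disjoint union of finite étale covers. Each of these is quasi-compact, so it lies in some $B_j$.

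Apply Step 1 to the pullbacks of $X$ and $\mathcal U$ to $\mathbb D^{n+m}$. The resulting map $E\to V^{\mathrm{an}}$ is then a de Jong covering, and its pullback to $X$ splits $\mathcal U$. ∎

## 6. Sections

Let $X/K$ be as in Theorem D. We use two published theorems.

> **Pop–Stix** [PS, Main Result]. The image of every section of $\pi_1(X)\to G_K$ stabilises a valuation, extending the $p$-adic valuation of $K$, on the function field of the universal pro-finite-étale cover of $X$.

> **Koenigsmann** [Ko]. The image of every section of $G_{K(X)}\to G_K$ lies in a decomposition group of a point of $X(K)$.

**Proof of Theorem D.** Injectivity is classical [St, Chapter 7]. It follows from Kummer theory on the Jacobian $J$, because $J(K)$ is profinite.

Let $s$ be a section, and let $\mathcal O$ be the valuation ring given by Pop–Stix. For a connected finite étale Galois cover $X'\to X$, put $\mathcal O'=\mathcal O\cap K(X')$.

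The ring $\mathcal O'[1/p]$ is a valuation ring containing $K$, so it is the local ring of a scheme point $\xi$ of $X'$. The image of $\mathcal O'$ in $\kappa(\xi)$ is a valuation ring in which $\sqrt{(p)}$ has height one. Localising at this prime gives an absolute value on $\kappa(\xi)$ extending that of $K$. This is a Berkovich point $x'$ of $X'$.

The points $x'$ are compatible as $X'$ varies, and they are fixed by $s(G_K)$. Let $x$ be their common image in $X$. The stabiliser of $x'$ in $\mathrm{Gal}(X'/X)$ is $\mathrm{Gal}(\mathcal H(x')/\mathcal H(x))$. Hence $s(G_K)$ lies in the image of $G_x\to\pi_1(X)$.

By Theorem A, this map is an isomorphism onto its image. So $s$ lifts to a continuous section $G_K\to G_x$.

If $x$ is a closed point, this forces $x\in X(K)$, and $s$ is the section attached to $x$. Otherwise $K(X)\subset\mathcal H(x)$, and the composite
$$G_K\to G_x\to G_{K(X)}$$
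is a section lifting $s$. By Koenigsmann's theorem, its image lies in a decomposition group of some $y\in X(K)$. Projecting to $\pi_1(X)$ shows that $s$ is the section attached to $y$. ∎

## References

- [Ac] P. Achinger, *Wild ramification and $K(\pi,1)$ spaces*, Invent. Math. 210 (2017).
- [BPR] M. Baker, S. Payne, J. Rabinoff, *On the structure of non-Archimedean analytic curves*, Contemp. Math. 605 (2013).
- [Bg] L. Berger, *Représentations $p$-adiques et équations différentielles*, Invent. Math. 148 (2002).
- [B1] V. Berkovich, *Spectral theory and analytic geometry over non-Archimedean fields*, AMS, 1990.
- [B2] V. Berkovich, *Étale cohomology for non-Archimedean analytic spaces*, Publ. Math. IHÉS 78 (1993).
- [dJ] A. J. de Jong, *Étale fundamental groups of non-Archimedean analytic spaces*, Compositio Math. 97 (1995).
- [DMY] H. Diao, Y. S. Moon, Z. Yao, *A $p$-adic monodromy theorem for curves*, arXiv:2609.11106.
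- [Ga] H. Gao, *Breuil–Kisin modules and integral $p$-adic Hodge theory*, J. Eur. Math. Soc. 25 (2023).
- [GH] B. Gross, M. Hopkins, *Equivariant vector bundles on the Lubin–Tate moduli space*, Contemp. Math. 158 (1994).
- [GY] H. Guo, Z. Yang, *Pointwise criteria of $p$-adic local systems*, arXiv:2409.19742.
- [Hu] R. Huber, *Étale cohomology of rigid analytic varieties and adic spaces*, Vieweg, 1996.
- [II] *$p$-adic Hodge theory of de Rham local systems, II: semistable reduction theorem and monodromy*, arXiv:2612.02411.
- [Ko] J. Koenigsmann, *On the 'section conjecture' in anabelian geometry*, J. reine angew. Math. 588 (2005).
- [Le] E. Lepage, *Resolution of nonsingularities for Mumford curves*, Publ. RIMS 49 (2013).
- [LL] B. Lawrence, S. Li, *A counterexample to an optimistic guess about étale local systems*, arXiv:2002.03799.
- [LZ] R. Liu, X. Zhu, *Rigidity and a Riemann–Hilbert correspondence for $p$-adic local systems*, Invent. Math. 207 (2017).
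- [Mo] K. Mondal, *Potential semistability of finite height Galois representations: relative case*, arXiv:2606.26043.
- [MT] S. Mochizuki, S. Tsujimura, *Resolution of nonsingularities, point-theoreticity, and metric-admissibility for $p$-adic hyperbolic curves*, RIMS preprint 1974 (2023).
- [PS] F. Pop, J. Stix, *Arithmetic in the fundamental group of a $p$-adic curve*, J. reine angew. Math. 725 (2017).
- [S1] P. Scholze, *Perfectoid spaces*, Publ. Math. IHÉS 116 (2012).
- [S2] P. Scholze, *$p$-adic Hodge theory for rigid-analytic varieties*, Forum Math. Pi 1 (2013).
- [S3] P. Scholze, *Perfectoid spaces: a survey*, Current Developments in Mathematics 2012.
- [Sh] K. Shimizu, *A $p$-adic monodromy theorem for de Rham local systems*, Compositio Math. 158 (2022).
- [St] J. Stix, *Rational points and arithmetic of fundamental groups*, Lecture Notes in Math. 2054, Springer, 2013.
- [Ta] A. Tamagawa, *Resolution of nonsingularities of families of curves*, Publ. RIMS 40 (2004).
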